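\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ret}{\operatorname{Ret}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Minimal cuts and $3$-dimensional\\ Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

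\begin{abstract}
We prove that a $3$-dimensional Poincar\'e duality group with polynomially
bounded Dehn function is the fundamental group of a closed aspherical
$3$-manifold. This characterizes the fundamental groups of all closed aspherical
$3$-manifolds other than Sol manifolds. The main step is to show that an
atoroidal $PD(3)$ pair with toral boundary and a polynomial isoperimetric
inequality is relatively hyperbolic; the manifold is then supplied by the recent
solution of Cannon's conjecture. The proof studies area minimizing cuts of
polynomial size in large balls of a Cayley graph.
\end{abstract}

\section{Introduction}

This paper is about area minimizing cuts in Cayley graphs, and what they say
about $3$-dimensional Poincar\'e duality groups ($PD(3)$ groups). Our aim is a
partial answer to Wall's question \cite{Wall}: is every $PD(3)$ group the
fundamental group of a closed aspherical $3$-manifold? Kapovich and Kleiner
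\cite{KK} developed coarse Alexander duality in order to carry $3$-manifold
arguments over to these groups. Castel \cite{Castel} then showed that an
orientable $PD(3)$ group splits along copies of $\Z^2$ into Seifert pieces and
atoroidal pieces. Cannon's conjecture has recently been proved \cite{Cannon}, and
it implies its toral relative version \cite{GMS}. What remains of Wall's question
is therefore \emph{weak hyperbolization}: one has to show that the atoroidal
pieces are relatively hyperbolic. For $3$-manifolds this comes from Haken
hierarchies or from the Ricci flow, and neither is available for groups.

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely presented $PD(3)$ group whose Dehn function is bounded
by a polynomial. Then $\Gamma$ is the fundamental group of a closed aspherical
$3$-manifold.
\end{theorem}

The hypothesis holds for every closed aspherical $3$-manifold which is not
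modelled on Sol, so we get a characterization.

\begin{corollary}\label{characterization}
A group is the fundamental group of a closed aspherical $3$-manifold not modelled
on Sol if and only if it is a finitely presented $PD(3)$ group with polynomially
bounded Dehn function.
\end{corollary}

By a \emph{toral pair} we mean an orientable $PD(3)$ pair $(G,\cP)$ in which $G$
is finitely presented and the peripheral subgroups are isomorphic to $\Z^2$; we
allow $\cP=\emptyset$. It is \emph{atoroidal} if $G$ is not virtually $\Z^2$ and
every $\Z^2$ in $G$ is conjugate into a peripheral subgroup. The next theorem is
the main step. Unlike Theorem \ref{main}, it does not depend on the preprint
\cite{Cannon}.

\begin{theorem}\label{weakhyp}
Let $(G,\cP)$ be an atoroidal toral pair. If $G$ satisfies a polynomial
isoperimetric inequality for mod $2$ fillings of loops, then $G$ is hyperbolic
relative to $\cP$.
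\end{theorem}

Poincar\'e duality turns fillings of loops into cuts. We say that a group
\emph{has polynomial cuts} if there are balls of arbitrarily large radius $R$
whose centers lie on area minimizing cuts of area at most $R^q$, for a fixed $q$.
Theorem \ref{weakhyp} will be deduced from the following result, which makes no
reference to duality. Precise definitions are in section \ref{geomprelim}.

\begin{theorem}\label{cuts}
Let $G$ be a finitely presented torsion-free group which has polynomial cuts.

1. If $G$ is amenable, then a finite index subgroup of $G$ maps onto $\Z$.

2. If $G$ is not amenable, then one of the following conditions fails.
\begin{itemize}
\item[(A)] The maximal abelian subgroups of $G$ are finitely generated and
malnormal.
\item[(B)] No abelian subgroup coarsely separates $G$.
\item[(C)] For every $k$ there is a $K$ with the following property. A finite mod
$2$ $1$-cochain whose coboundary lies in two balls of radius $k$ differs in at
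most $K$ edges from the coboundary of a finite set.
\end{itemize}
\end{theorem}

We do not settle Wall's question in general, nor the conjecture of \cite{KK} that
finitely generated groups acting freely and non-cocompactly on coarse $PD(3)$
spaces are finitely presented. The polynomial bound is essential to our method,
since the minimal cuts of a closed hyperbolic $3$-manifold group have exponential
size. Some applications are given in section \ref{appl}.

The closest earlier result is the theorem of Kapovich and Kleiner \cite{KK2} that
a $CAT(0)$ $PD(3)$ group is hyperbolic or contains $\Z^2$. Its proof starts from a
flat plane. Under our hypothesis there is no evident plane to start from, and the
minimal surfaces we use may have any genus. Homological isoperimetric inequalities
were applied to Poincar\'e duality groups in \cite{KiKr,HT}, and small separating
sets in hyperbolic groups are studied in \cite{BGT}. We borrow several ideas.
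Counting the perimeters of corners of cuts of (almost) least area is classical
\cite{DKL,Dunwoody,Benczur,PS}, and the property it yields in Lemma \ref{count} is
the weak compatibility of \cite{BD}. Invariant measures were obtained from large
minimal fillings in \cite{MO}. Haussler's packing lemma was used to produce
approximate stabilizers in \cite{AFZ,CP}.

To explain the proof, suppose that $G$ is a non-amenable $PD(3)$ group which is
not hyperbolic and contains no $\Z^2$. Some minimal fillings reach far from their
boundaries, and these give polynomial cuts. At a suitable scale, a cut of least
area still has almost least area after it is translated a long way. Three
translates then cannot cross like coordinate planes, because some octant would
have only $3/4$ of the least area. This bounds the Vapnik--Chervonenkis dimension
of the family of translates. Together with the polynomial bound, it gives a
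Margulis lemma: elements which almost preserve a ``box'' of translates commute.
Averaging the translates gives an invariant measure on cuts of the whole group,
and there are three possibilities.

1. The cuts do not cross. Then $G$ acts on an $\R$-tree with abelian arc
stabilizers.

2. They cross along bounded sets. Then they are long tubes, which cannot be
minimal.

3. They cross along unbounded sets. Then they stay close to an abelian subgroup.

\noindent Each case contradicts Poincar\'e duality.

\head{Organization of the paper.} Sections \ref{geomprelim} and \ref{groupprelim}
contain definitions and background, and show that atoroidal pairs satisfy
(A)--(C). In section \ref{least} we choose the extremal cuts. Section \ref{limit}
constructs the limit measure, and section \ref{margulis} proves the Margulis
lemma. Theorem \ref{cuts} is proved in section \ref{proofcuts}, and Theorems
\ref{main} and \ref{weakhyp} in section \ref{proofmain}.

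\head{Suggestions to the reader.} A reader willing to accept Theorem \ref{cuts}
can pass from section \ref{groupprelim} to section \ref{proofmain}. Sections
\ref{least}--\ref{proofcuts} use nothing from section \ref{groupprelim} except its
first part.

\section{Geometric preliminaries}\label{geomprelim}

{\bf Cochains and cuts.} Let $G$ be a finitely presented torsion-free group. Fix a
finite symmetric generating set $\Sigma$ such that the complex $X$ obtained by
filling the triangles of the Cayley graph is simply connected. The group $G$ acts
freely on $X$ on the left. We write $B(R)\subset G$ for the $R$-ball about $1$.
Chains and cochains have coefficients mod $2$ unless we say otherwise. We identify
them with sets of cells, and $|c|$ is the number of cells in $c$. Thus for
$A\subset G$, $\delta A$ is the set of edges with exactly one endpoint in $A$.

Let $\Per_R(A)$ be the number of edges of $\delta A$ with both endpoints in
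$B(R)$. The set $A$ is \emph{$R$-minimal} if $\Per_R(A)\le\Per_R(A')$ whenever
$A'$ agrees with $A$ outside $B(R-1)$. Put
$$m(R)=\min\{\Per_R(A)\mid \mbox{$A$ is $R$-minimal and $\delta A$ has an edge at
$1$}\},$$
with $\min\emptyset=\infty$. The function $m$ is nondecreasing. We say that $G$
\emph{has polynomial cuts} if there is a $q$ such that $m(R)\le R^q$ for
infinitely many $R$.

Let $Z\subset G$ be a subgroup. A set of vertices or edges is \emph{$Z$-finite} if
it lies in finitely many $Z$-orbits. The subgroup $Z$ \emph{coarsely separates}
$G$ if there is a set $D\subset G$ such that $\delta D$ is $Z$-finite, while $D$
and $D^c$ are not. This happens when $G$ splits over $Z$.

\head{Random walks.} Let $(w_j)$ be the simple random walk starting at $1$, and
let $T$ be its Markov operator, $Tf(g)=|\Sigma|^{-1}\sum_{s\in\Sigma}f(gs)$. If
$G$ is not virtually nilpotent, then for every $\epsilon>0$ there is a
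$c_\epsilon>0$ with
\begin{equation}\label{isoper}
|\delta F|\ge c_\epsilon|F|^{1-\epsilon}\quad\mbox{for all finite $F\subset G$,}
\end{equation}
and $\sup_g\Prob(w_j=g)$ decays faster than any power of $j$; see \cite{VSC}. If
$G$ is not amenable, then the norm $\rho$ of $T$ on $\ell^2(G)$ is less than $1$.

\head{Families of bounded VC-dimension.} A family of subsets of a set has
\emph{VC-dimension at most $d$} if there are no $d+1$ points from which it cuts
out all $2^{d+1}$ subsets. Suppose the ground set is finite and carries a measure
of total mass at most $M$. By \cite{Haussler}, for $0<\tau<1$ such a family can be
divided into at most $C(d,M)\tau^{-d}$ classes so that two members of one class
differ by a set of measure at most $\tau$.

\head{A criterion for hyperbolicity.} We need a mod $2$ version of a well known
fact. A \emph{circuit} is an embedded edge loop.

\begin{lemma}\label{criterion}
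Let $W$ be a connected simplicial complex, not necessarily locally finite. Suppose
that every circuit of length $k$ bounds a chain lying within distance $o(k)$ of
it, uniformly over all circuits. Then the $1$-skeleton of $W$ is hyperbolic.
\end{lemma}

\begin{proof}
Otherwise some asymptotic cone is not an $\R$-tree. Any two points of the cone are
joined by a limit of geodesics. So one such limit has an interior point which does
not separate its endpoints, and the detour may be taken to be a finite union of
limits of geodesics. Hence there are a constant $C$ and, for arbitrarily large
$D$, a geodesic $[x,x']$ in $W$, a vertex $y\in[x,x']$, and a path from $x'$ to
$x$ missing the $D$-ball about $y$, of total length at most $CD$.

This loop is a sum of circuits, so for large $D$ it bounds in its
$D/10$-neighborhood $N$. The edges joining the spheres of radii $d(x,y)$ and
$d(x,y)+1$ about $x$ form a cocycle. Those lying in $N$ are either within $D/2$ of
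$y$ or farther than $4D/5$ from $y$. The former constitute a cocycle on $N$ which
takes the value $1$ on the loop. This is a contradiction.
\end{proof}

\section{Group theoretic preliminaries}\label{groupprelim}

{\bf Malnormal abelian subgroups.} Suppose $G$ is torsion-free and satisfies (A).
Then distinct maximal abelian subgroups intersect trivially, and a subgroup with a
nontrivial abelian normal subgroup is abelian. In particular, virtually solvable
subgroups are abelian. An \emph{abelian coset} is a coset of an abelian subgroup.
Let $W_l(a,b)$ be the set of elements represented by words of length at most $l$
in $a^{\pm1},b^{\pm1}$.

\begin{lemma}\label{cosets}
1. Let $Z\neq Z'$ be maximal abelian subgroups, and let $S\subset Z$, $S'\subset
Z'$ be finite. An abelian coset contains at most $|S|+|S'|$ of the $|S||S'|$
elements of $SS'$.

2. For every $d$ there is an $l_0$ such that if $l\ge l_0$ and $ab\ne ba$, then
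$W_l(a,b)$ cannot be covered by $l^d$ abelian cosets.
\end{lemma}

\begin{proof}
1. Suppose $yy'$, $y_1y'$ and $yy_1'$ lie in $Z''g$, where $Z''$ is maximal
abelian, $y\ne y_1$ are in $S$, and $y'\ne y_1'$ are in $S'$. Then $Z''=Z$ and
$Z''=yZ'y^{-1}$, so $Z=Z'$. Hence each pair $(y,y')$ with product in the coset is
the only such pair in its row or in its column.

2. Put $l'=\lfloor l/5\rfloor$. The group $\langle a,b\rangle$ is not virtually
nilpotent. By the uniform version of Gromov's theorem \cite{ST},
$|W_{l'}(a,b)|\ge l^{2d+1}$ once $l$ exceeds a constant depending only on $d$. If
$l^d$ abelian cosets cover $W_l(a,b)$, then some maximal abelian subgroup $Z$
meets $W_{2l'}(a,b)$ in a set $S$ with $|S|\ge l^{d+1}$. Choose $s\in\{a,b\}-Z$.
The set $S\cdot sSs^{-1}$ lies in $W_l(a,b)$, and by part 1 it takes at least
$|S|/2>l^d$ abelian cosets to cover it.
\end{proof}

\head{Poincar\'e duality pairs.} We refer to \cite{BE} for $PD(n)$ pairs. Let
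$(G,\cP)$ be a toral pair. Choose a simplicial $K(G,1)$ with finite skeleta which
contains disjoint tori representing the peripheral subgroups. Let $Y$ be its
universal cover and $\partial Y$ the preimage of the tori. The components of
$\partial Y$ will be called \emph{planes}. By attaching cells of dimension at
least $3$ we make $X$ contractible, with cocompact skeleta. Duality gives
$G$-equivariant chain homotopy equivalences
\begin{equation}\label{duality}
C_*(Y,\partial Y)\stackrel{\bar P}{\longrightarrow}C^{3-*}_c(X)
\stackrel{P}{\longrightarrow}C_*(Y,\partial Y).
\end{equation}
In each degree these maps and the chain homotopies have bounded displacement, as
in \cite{KK}, and they multiply the number of cells by at most a constant. For
every subgroup $K$ we also have
\begin{equation}\label{coverduality}
H^i_c(K\backslash X;\Q)\simeq H_{3-i}(K\backslash Y,K\backslash\partial Y;\Q).
\end{equation}
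If $\cP\ne\emptyset$ then $G$ has cohomological dimension $2$.

\begin{theorem}[Castel \cite{Castel}]\label{jsj}
Let $(G,\cP)$ be a toral pair.

1. The centralizer of a nontrivial element is cyclic, or is the fundamental group
of a compact aspherical Seifert manifold.

2. $(G,\cP)$ is obtained by gluing finitely many toral pairs along peripheral
subgroups. Each of them is atoroidal or is the pair of a compact Seifert manifold.
\end{theorem}

In part 2 we count the $I$-bundles over the torus and the Klein bottle as Seifert
manifolds. The vertex groups are finitely presented because $G$ and the edge
groups are.

\begin{lemma}\label{abc}
If $(G,\cP)$ is an atoroidal toral pair, then $G$ satisfies (A), (B) and (C).
\end{lemma}

\begin{proof}
(A) By (\ref{coverduality}), the kernel of $H_2(K\backslash\partial Y;\Q)\to
H_2(K;\Q)$ has dimension at most $1$, and it vanishes if $[G:K]=\infty$. Thus a
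subgroup $K\simeq\Z^2$ stabilizes exactly one plane. Also $G$ has no subgroup
$K\simeq\Z\times F_2$, since its infinitely many conjugacy classes of maximal
abelian subgroups would give infinitely many tori in $K\backslash\partial Y$.

By Theorem \ref{jsj}, a noncyclic centralizer $C$ of a nontrivial element is
therefore virtually nilpotent and contains $\Z^2$. Then $\cP\neq\emptyset$, so $C$
has dimension $2$ and is virtually $\Z^2$. It preserves the unique plane
stabilized by a normal $\Z^2$ of finite index. So the centralizers of nontrivial
elements are cyclic groups and plane stabilizers. They are the maximal abelian
subgroups, and distinct ones intersect trivially. Plane stabilizers are
self-normalizing, by the uniqueness of the plane. If $g\ne1$ normalizes a cyclic
centralizer $Z$, then $1\neq g^2\in Z$, so $g\in Z$. This proves (A), and shows
that no nontrivial element stabilizes two planes.

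(B) Suppose an abelian subgroup $Z$ coarsely separates $G$. Then some connected
$Z$-invariant $Z$-finite subgraph has two complementary components which are not
$Z$-finite. Let $K\subset Z$ be the stabilizer of one of them. Then $K\backslash
X$ has at least two ends, so $H_2(K\backslash Y,K\backslash\partial Y;\Q)\ne0$. If
$K$ stabilizes a plane, then one component of $K\backslash\partial Y$ is homotopy
equivalent to $K\backslash Y$ and the others are contractible. If not, then $K$ is
cyclic and all components are contractible. In both cases this homology group
vanishes.

(C) Since $H^1_c(X)\simeq H_2(Y,\partial Y)=0$, it suffices to show that the
coboundary $\delta u$ of the given cochain $u$ has a primitive of bounded size. If
the two balls are a bounded distance apart, there are finitely many possibilities
for $\delta u$ up to translation. If they are far apart, then $\delta u=\beta+\beta'$,
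with one cocycle in each ball. These cocycles have the same class in
$H^2_c(X)\simeq\tilde H_0(\partial Y)$. This class is a sum of an even number of
planes, each passing within a bounded distance of both balls. No nontrivial
element stabilizes two planes, so by cocompactness the set where two planes are
within a given distance has uniformly bounded diameter. Hence the class is zero.
Again there are finitely many possibilities for each of $\beta,\beta'$ up to
translation.
\end{proof}

The proof of the next lemma follows an argument of Kochloukova \cite{Koch}.

\begin{lemma}\label{novikov}
Let $(G,\cP)$ be an atoroidal toral pair with $G$ amenable. Then no finite index
subgroup of $G$ maps onto $\Z$.
\end{lemma}

\begin{proof}
Suppose otherwise. After passing to a finite index subgroup, there is an
epimorphism $\chi:G\to\Z$ which is nonzero on each peripheral subgroup. (When
$\cP\ne\emptyset$, recall that the kernel of $H_1(G\backslash\partial Y;\Q)\to
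H_1(G;\Q)$ is isotropic.) Let $\Lambda_\pm$ be the Novikov completions of $\Z G$
with respect to $\pm\chi$. Since $G$ is finitely presented and contains no
nonabelian free group, \cite{BNS,Sikorav} give
$H_0(G;\Lambda_+)=H_1(G;\Lambda_+)=0$, after possibly changing the sign of $\chi$.
Also $H^3(G;\Lambda_+)=0$, by dimension or by duality.

Let $\Lambda\subset\Lambda_+$ be the subring of series whose $\ell^1$-norm on
$\chi^{-1}(j)$ grows at most exponentially in $j$. Truncating chain homotopies and
summing geometric series, we see that the same three groups vanish over $\Lambda$.
Let $P_*$ be a resolution of $\Z$ of length at most $3$ by finitely generated
projective modules. Then $\Lambda\otimes P_*$ is homotopy equivalent to a finitely
generated projective module in degree $2$. For small $\lambda>0$, the substitution
$g\mapsto\lambda^{\chi(g)}g$ turns an idempotent matrix defining this module into
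an idempotent matrix over $\ell^1(G)$. Its von Neumann trace is the $\ell^2$-Euler
characteristic of $G$, which is zero \cite{CG}. So the idempotent is zero, by
Kaplansky's theorem.

Thus $H_*(G;\Lambda_+)=0$. The same holds for the peripheral subgroups, so duality
gives $H_*(G;\Lambda_-)=0$. Hence $\ker\chi$ is finitely generated
\cite{BNS,Sikorav}, and $G$ is the fundamental group of a surface bundle over the
circle \cite{BKK}. Being amenable, $G$ is then virtually solvable, hence abelian
by (A). This is impossible for an atoroidal pair.
\end{proof}

\section{Cuts of almost least area}\label{least}

In this section $G$ has polynomial cuts and is not virtually nilpotent.

Let $R_1$ be one of the large radii at which $m$ is polynomially bounded, and put
$n=\lfloor R_1^{1/4}\rfloor$ and $r=n^2$. Since $m(R_1)<(9/8)^n$, one of the radii
$R=R_1-3ri$, $0\le i<n$, satisfies $m(R)\le\frac98m(R-3r)$. Put $m_0=m(R-3r)$, and
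let $A$ be an $R$-minimal set realizing $m(R)$. For a fixed $q$ and infinitely
many $n$ we obtain
\begin{equation}\label{scale}
\Per_R(A)\le\tfrac98m_0\le n^q .
\end{equation}
We usually suppress the dependence on $n$, and always take $n$ large.

Write $\Per=\Per_{R-r}$. For $g\in B(r)$ put $A_g=g^{-1}A$. We call these sets and
their complements \emph{translates}; they have $\Per\le\frac98m_0$. A set
$D\subset G$ is \emph{tight} if $\Per(D)\le\frac54m_0$, and \emph{thick} if
$|D\cap B(2r)|\ge n^{3q}$. Three sets divide $G$ into eight \emph{atoms}, labelled
by $\{0,1\}^3$, where $1$ stands for membership. The \emph{parity} of an atom is
that of the sum of its labels.

\begin{lemma}\label{count}
1. If $D$ and $D^c$ are thick, then $\Per(D)\ge m_0$.

2. If $D,D'$ are translates and both $D\cap D'$ and $D^c\cap D'^c$ are thick, then
$D\cap D'$ is tight.

3. For three tight sets, the four atoms of a given parity are not all thick.
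\end{lemma}

\begin{proof}
1. Suppose $\Per(D)<m_0$. Let $\hat D$ be an $(R-r)$-minimal set which agrees with
$D$ outside $B(R-r-1)$. Then $|\delta(D\sd\hat D)|\le2n^q$, so $|D\sd\hat
D|<n^{3q}$ by (\ref{isoper}). Thus $\hat D$ and its complement both meet $B(2r)$,
and $\delta\hat D$ has an edge at some $x\in B(2r)$. The set $x^{-1}\hat D$ is
$(R-3r)$-minimal. Hence $\Per(D)\ge\Per(\hat D)\ge m_0$.

2. We have $\Per(D\cap D')+\Per(D^c\cap D'^c)\le\Per(D)+\Per(D')\le\frac94m_0$.
Now apply part 1 to the second term.

3. Two atoms of the same parity differ in two labels. So the sum of the perimeters
of the four atoms is at most the sum of the perimeters of the three sets. This is
at most $\frac{15}4m_0<4m_0$.
\end{proof}

We now smooth the cut. Put
$$f_n(g)=T^r1_A(g)=\Prob(gw_r\in A).$$

\begin{lemma}\label{smooth}
1. The numbers $|A\cap B(n)|$ and $|A^c\cap B(n)|$ grow faster than any power of
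$n$.

2. For $j\le r$ we have
$\|T^{j+1}1_A-T^j1_A\|_{\ell^2(B(r))}\le\|T\|^j\sqrt{2n^q}$. In particular,
$\|f_n-1_A\|_{\ell^2(B(r))}$ is bounded by a power of $n$.
\end{lemma}

\begin{proof}
1. Let $v(j)=|A\cap B(j)|$, so $v(1)\ge1$. Comparing $A$ with $A-B(j)$, we see
that at least half of the edges of $\delta(A\cap B(j))$ lead to $A-B(j)$. By
(\ref{isoper}), $2|\Sigma|(v(j+1)-v(j))\ge c_\epsilon v(j)^{1-\epsilon}$. So $v(n)$
is at least a constant multiple of $n^{1/\epsilon}$. The same applies to $A^c$.

2. On $B(r)$ the difference equals $T^je$, where $e$ is the restriction of
$T1_A-1_A$ to $B(2r)$. The function $e$ is bounded by $1$ and supported on
endpoints of edges of $\delta A$.
\end{proof}

\section{The limit measure}\label{limit}

In this section and the next, $G$ has polynomial cuts and is not amenable. For
$s\in[0,1]$ put $\varphi(s)=\min(s,1-s)$, and write
$\varphi_n=\varphi\circ f_n$. For a function $f$ on $G$ put $H_f=\{f>1/2\}$.

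By Lemma \ref{smooth}, $\|Tf_n-f_n\|_{\ell^2(B(r))}\to0$. So $f_n$ satisfies the
Harnack inequality $f_n(g)\ge f_n(gs)/|\Sigma|-o(1)$ for $g\in B(r)$ and
$s\in\Sigma$, and so does $1-f_n$. In particular $\varphi_n\ge\theta_0:=1/(3|\Sigma|)$
at both ends of every edge of $\delta H_{f_n}$ in $B(r)$. The same bound holds for
harmonic functions $G\to[0,1]$.

Lemma \ref{smooth} also shows that $\delta H_{f_n}$ has an edge in $B(n)$, and
that $\sum_{B(r)}\varphi_n^2$ is bounded by a power of $n$. The sum of
$\varphi_n^2$ over $B(t)$ therefore cannot grow by the factor $1+n^{-1/3}$ each
time $t\in[n,2n]$ increases by $2\sqrt n$. So we can choose $t\in[n,2n]$ such that
the \emph{shell} $B(t+\sqrt n)-B(t-\sqrt n)$ satisfies
\begin{equation}\label{shell}
\sum_{\rm shell}\varphi_n^2\le n^{-1/3}N,\qquad\mbox{where }
N:=\sum_{B(t)}\varphi_n^2\ge\theta_0^2 .
\end{equation}

Let $G$ act on $[0,1]^G$ by $(xf)(y)=f(x^{-1}y)$. Let $\mu_n$ be the measure which
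gives mass $1/N$ to $g^{-1}f_n$ for each $g\in B(t)$. Since
$\int\varphi(f(1))^2d\mu_n=1$, we can pass to a subsequence along which $\mu_n$
converges vaguely on $\{0<f(1)<1\}$ to a Radon measure $\mu$. It is carried by the
space $\cH$ of harmonic functions $G\to(0,1)$. The sets
$\cH_\theta=\{f\in\cH\mid\varphi(f(1))\ge\theta\}$ are compact and exhaust $\cH$.

\begin{lemma}\label{measure}
The measure $\mu$ is nonzero and $G$-invariant. For $\mu$-almost every $f$ and
every $x\in G$, the sequence $f(xw_j)$ almost surely tends to $0$ or $1$.
\end{lemma}

\begin{proof}
Let $u$ be the restriction of $f_n-1_{H_{f_n}}$ to $B(t)$. Then $\|u\|^2=N$, so
$\|(1-T)u\|\ge(1-\rho)\sqrt N$. By (\ref{shell}), the norm of $(1-T)u$ outside
$B(t-1)$ is $o(\sqrt N)$. On $B(t-1)$ it agrees, up to an error of norm $o(1)$,
with $(T-1)1_{H_{f_n}}$. This function is bounded by $1$ and is supported where
$\varphi_n\ge\theta_0$. Hence $\mu(\cH_{\theta_0})\ge(1-\rho)^2$.

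For fixed $x$, the set $B(t)\sd B(t)x$ lies in the shell. Together with the
Harnack inequality this gives invariance.

Let $T_\mu$ be the operator on $L^2(\mu)$ which averages over $\Sigma$. Given a
continuous compactly supported $F$, apply the inequality $|\langle
Tv,v\rangle|\le\rho\|v\|^2$ to $v(g)=F(g^{-1}f_n)1_{B(t)}(g)$, divide by $N$, and
pass to the limit. This gives $\|T_\mu\|\le\rho$. The function
$\Phi(f)=\varphi(f(1))$ lies in $L^2(\mu)$, so $T_\mu^j\Phi\to0$ almost everywhere.
But $T_\mu^j\Phi(f)$ is the expectation of $\varphi(f(w_j))$, and $f(w_j)$ is a
bounded martingale.
\end{proof}

Let $\cS$ be the invariant conull set of those $f$ in the support of $\mu$ which
satisfy the conclusion of the lemma. Let $\nu$ be the harmonic measure on the
Poisson boundary; subsets of the boundary will be taken modulo null sets. Each
$f\in\cS$ has the form $f(x)=x\nu(E_f)$ for a set $E_f$ with $0<\nu(E_f)<1$. We
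call $E_f$ and $E_f^c$ the \emph{sides} of $f$. A \emph{corner} of $f,f'$ is the
intersection of a side of $f$ with a side of $f'$. The functions \emph{cross} if
all four corners are non-null. Equivalently, none of the inequalities
$$f\le f',\qquad f'\le f,\qquad f+f'\le1,\qquad f+f'\ge1$$
holds on all of $G$. So the set $\cC\subset\cS\times\cS$ of crossing pairs is
open.

The sides $E_f,E_f^c$ correspond to the sets $H_f,H_f^c\subset G$. By the maximum
principle, if $f'\ne1-f$ then disjoint sides of $f$ and $f'$ correspond to
disjoint subsets of $G$. In particular, if $f$ and $f'$ do not cross, then one of
$H_f,H_f^c$ is disjoint from one of $H_{f'},H_{f'}^c$.

Let $\cC_f$ be the set of functions in $\cS$ which cross $f$. The next lemma says
that they are linearly ordered along $f$.

\begin{lemma}\label{chain}
Let $f\in\cS$. One can choose $\tilde f'\in\{f',1-f'\}$ for each $f'\in\cC_f$ so
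that the sets $E_f\cap E_{\tilde f'}$ are totally ordered by inclusion. The
resulting total preorder on $\cC_f$ is unique up to reversal, and its closed
intervals have finite measure.
\end{lemma}

\begin{proof}
We first explain how to apply Lemma \ref{count}. Given $h_1,\dots,h_k\in\cS$,
choose $g_i\in B(t)$ with $g_i^{-1}f_n\to h_i$ pointwise. For fixed $j$, Lemma
\ref{smooth} gives $\Prob(w_r\in A_{g_i}\mid w_j)\to h_i(w_j)$ as $n\to\infty$. For
large $j$ the number $h_i(w_j)$ is close to $0$ or $1$ with high probability. So
the probability that $w_r$ lies in a given Boolean combination of the $A_{g_i}$
tends to the $\nu$-measure of the same combination of the $E_{h_i}$. As
$\Prob(w_r=g)\le\rho^r$, non-null combinations are limits of thick ones. By Lemma
\ref{count}, then:

\smallskip\noindent
$(*)$ \emph{For three sets, each of which is a side of a function in $\cS$ or a
corner of a crossing pair, the four atoms of a given parity are not all non-null.}
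\smallskip

Each $f'\in\cC_f$ splits $E_f$ into two non-null parts. Suppose two such
splittings, given by $f'$ and $f''$, divide $E_f$ into four non-null parts. Since
both functions also split $E_f^c$, two opposite corners of $f',f''$ meet $E_f^c$.
Together with two of the four parts of $E_f$, they give four atoms of the same
parity, contrary to $(*)$. So any two of the splittings are nested.

Next suppose that three of the splittings have pairwise disjoint parts
$D_1,D_2,D_3$. The corners $E_f-D_i$ then have non-null atoms
$011,101,110,000$, contrary to $(*)$. Thus the tree dual to any finite set of
these splittings is a segment. This gives the order.

Finally, if $D\subset E_f\cap E_{\tilde f'}\subset D'$, then
$\varphi(f'(1))\ge\min(\nu(D),\nu(E_f-D'))$. So a closed interval lies in some
$\cH_\theta$.
\end{proof}

\begin{lemma}\label{maxprinciple}
Assume (B). Let $f\in\cH$, and let $Z\subset G$ be abelian. Then $\delta H_f$
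contains no nonempty $Z$-finite cocycle.
\end{lemma}

\begin{proof}
Such a cocycle has the form $\delta D$, and by (B) we may take $D$ to be
$Z$-finite and nonempty. Since $[G:Z]=\infty$, the random walk from a point $x\in
D$ almost surely leaves $D$, and so it crosses $\delta H_f$. Stop it just after
its first crossing. Then $f(x)$ is an average of values of $f$ taken on the other
side of $\delta H_f$, which is absurd.
\end{proof}

\section{A Margulis lemma for cuts}\label{margulis}

For $\theta,c>0$ put
$\Ret(\theta,c)=\{x\in G\mid\mu(\cH_\theta\cap x\cH_\theta)\ge c\}$.

\begin{proposition}\label{cover}
If $G$ satisfies (A), then $\Ret(\theta,c)$ is covered by finitely many abelian
cosets.
\end{proposition}

The proof occupies this section, and takes place at a large finite stage $n$. We
fix $\theta$ and $c$. For $S\subset G$ write $\|S\|=|S\cap B(t)|/N$.

\head{Boxes.} For finite nonempty sets $U,V\subset G$, define the \emph{box}
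$$[U,V]=\{g\in G\mid gU\subset A,\ gV\subset A^c\}.$$
The elements of $U\cup V$ are its \emph{test points}. An intersection of two boxes
is a box, and $[U,V]x^{-1}=[xU,xV]$.

Call a point of $B(2r)$ \emph{good} if every atom containing it, of any three sets
$A_g$ with $g\in B(t)$, is thick. At most $8|B(2n)|^3n^{3q}$ points of $B(2r)$ are
not good.

Let $z_1,\dots,z_j$ be independent copies of $w_r$. Each partition of the indices
into two sets, both with at least two elements, defines a \emph{basic box}
$[U,V]$. Let $\Omega$ be the union of the basic boxes. A given $g$ lies in
$\Omega$ with probability at most $j^2\varphi_n(g)^2/2$. If
$\varphi_n(g)>\theta/2$, this probability tends to $1$ uniformly as $j\to\infty$.
There are at most $8N/\theta^2$ such $g$ in $B(t+\sqrt n)$. So by Markov's
inequality we can fix $j=j(\theta,c)$ such that the following three statements
hold together with probability at least $1/4$.

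(a) $\|\Omega\|\le2j^2$.

(b) $\Omega$ has at most $\beta N$ points in the shell, where $\beta=2j^2n^{-1/3}$.

(c) All but $cN/8$ of the points of $B(t+\sqrt n)$ with $\varphi_n>\theta/2$ lie
in $\Omega$.

\noindent Since $\Prob(w_r=g)\le\rho^{n^2}$, while balls of radius $O(n)$ have
size $e^{O(n)}$, with probability tending to $1$ we also have:

(d) The points $xz_i$, for $x\in B(\sqrt n)$, are all good.

\noindent We fix $z_1,\dots,z_j$ satisfying (a)--(d). By (b),
\begin{equation}\label{translate}
\|Sx\|\le\|S\|+\beta\qquad\mbox{for $S\subset\Omega$ and $x\in B(\sqrt n)$.}
\end{equation}

An \emph{$L$-box} is a box which is contained in $\Omega$ and whose test points
have the form $xz_i$ with $x\in B(L)$. A box $Q$ is \emph{$\tau$-invariant} under
$x$ if $\|Q-Qx\|\le\tau$ and $\|Q-Qx^{-1}\|\le\tau$.

\begin{lemma}\label{pigeon}
There is a $C=C(j)$ with the following property. Let $L\le\sqrt n/2$ and
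$5\beta\le\tau<1$, and let $Q_1,Q_2$ be $L$-boxes. Then $B(L)$ can be divided into
at most $C\tau^{-8}$ classes so that, whenever $x_0,x,y$ lie in one class, the box
$Q_1\cap Q_2x_0^{-1}$ is $\tau$-invariant under $xy^{-1}$.
\end{lemma}

\begin{proof}
Let $Q=[U,V]$ be $Q_1$ or $Q_2$. We claim that the boxes with good test points cut
out a family of VC-dimension at most $4$ on $Q\cap B(t)$. Otherwise there are
$g_1,\dots,g_5\in Q\cap B(t)$ such that, for each $i$, some such box omits $g_i$
and contains the other four. One of its test points then lies in all of the sets
$A_{g_k}$ except $A_{g_i}$, or else lies in $A_{g_i}$ only. The same alternative
occurs for three indices. For these three sets, in the first case the atoms
$011,101,110$ contain good points and $000$ contains $V$. In the second case
$100,010,001$ contain good points and $111$ contains $U$. Both cases contradict
Lemma \ref{count}.

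Put $D_x=Q_1\cap Q_2x^{-1}$ and $D'_x=D_xx=Q_1x\cap Q_2$. By (d), for $x\in B(L)$
these boxes have good test points. By (a) and Haussler's lemma, we can divide
$B(L)$ into $C\tau^{-8}$ classes so that $\|D_x\sd D_y\|\le\tau/5$ and
$\|D'_x\sd D'_y\|\le\tau/5$ within each class. Now
$$D_{x_0}-D_{x_0}yx^{-1}\subset(D_{x_0}-D_x)\cup(D'_x-D'_y)x^{-1}
\cup(D_y-D_{x_0})yx^{-1}.$$
By (\ref{translate}) the right side has norm at most $3\tau/5+2\beta\le\tau$. The
same holds with $x$ and $y$ exchanged.
\end{proof}

\begin{lemma}\label{amplify}
For every $c_1>0$ there is a $\tau_0>0$ such that the following holds for every
$L_0$ and all sufficiently large $n$. If an $L_0$-box $Q_0$ with $\|Q_0\|\ge2c_1$
is $\tau_0$-invariant under $a_0,b_0\in B(L_0)$, then $a_0$ and $b_0$ commute.
\end{lemma}

\begin{proof}
Suppose they do not commute. We will repeatedly square the error. Put
$\tau_{i+1}=\tau_i^2$, $L_{i+1}=L_i/\tau_i$, and
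$l_i=\lfloor\tau_i^{-1/2}\rfloor$; note that $L_i\le L_0/\tau_i$. Choose $\tau_0$
so small that $\sum2\sqrt{\tau_i}<c_1$, that $C\tau_i^{-16}\le l_i^{33}$ and
$2l_i\le1/\tau_i$ for all $i$, and that part 2 of Lemma \ref{cosets} applies to
every $l_i$ with $d=33$.

Let $k$ be the first index with $\tau_k<n^{-1/20}$. For $i\le k$ we have
$\tau_i\ge n^{-1/10}\ge5\beta$ and $l_iL_i\le L_0n^{3/20}\le\sqrt n/2$. For these
$i$ we construct $L_i$-boxes $Q_i$ with $\|Q_i\|\ge2c_1-\sum_{h<i}2\sqrt{\tau_h}$,
and noncommuting elements $a_i,b_i\in B(L_i)$ under which $Q_i$ is
$\tau_i$-invariant.

Suppose these are given, and put $W=W_{l_i}(a_i,b_i)$. Applying (\ref{translate})
to the initial segments of a word, we get
\begin{equation}\label{words}
\|Q_i-Q_ix^{-1}\|\le l_i(\tau_i+\beta)\le2\sqrt{\tau_i}\qquad\mbox{for $x\in W$.}
\end{equation}
If $i<k$, apply Lemma \ref{pigeon} to two copies of $Q_i$, with $L=l_iL_i$ and
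$\tau=\tau_{i+1}$. This divides $W$ into at most $l_i^{33}$ classes. By Lemma
\ref{cosets}, one class does not lie in an abelian coset. So it contains elements
$x,x',y$ such that $a_{i+1}=xy^{-1}$ and $b_{i+1}=x'y^{-1}$ do not commute. Put
$Q_{i+1}=Q_i\cap Q_iy^{-1}$. By (\ref{words}) this completes the induction.

Now take $i=k$. By (\ref{words}), for each $x\in W$ there is a $g\in Q_k\cap B(t)$
with $gx\in Q_k$. Hence $|W|\le|\Omega\cap B(t+\sqrt n)|^2\le(4j^2N)^2$. This is
bounded by a fixed power of $n$, and so by a fixed power of
$l_k\ge\frac12n^{1/40}$. Since points are abelian cosets, this contradicts Lemma
\ref{cosets} for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Let $x\in\Ret(\theta,c)\cap B(L_0)$. For large $n$, at least $cN/2$ elements $g\in
B(t)$ satisfy $\varphi_n(g)>\theta/2$ and $\varphi_n(gx)>\theta/2$. By (c),
$\|\Omega\cap\Omega x^{-1}\|\ge c/4$. So there are basic boxes $Q_1,Q_2$ with
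$\|Q_1\cap Q_2x^{-1}\|\ge2c_1$, where $c_1=4^{-j}c/8$.

Sort the elements $x$ by the pair $(Q_1,Q_2)$, and then by Lemma \ref{pigeon} with
$\tau=\tau_0$. The number of classes is bounded independently of $L_0$. By Lemma
\ref{amplify}, applied with $2L_0$, the quotients $xy^{-1}$ of elements of one
class commute with each other. By compactness, all of $\Ret(\theta,c)$ can be
divided into finitely many classes with this property. Each lies in an abelian
coset.
\end{proof}

\section{The proof of Theorem \ref{cuts}}\label{proofcuts}

{\bf The amenable case.} Suppose $G$ is amenable and no finite index subgroup maps
onto $\Z$. Then $G$ is not virtually nilpotent, so section \ref{least} applies.
Two further consequences will be used. First, by the Tits alternative, every
finite dimensional representation of $G$ has finite image. Second, amenable left
orderable groups are locally indicable \cite{Morris}, so every order preserving
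action of a finite index subgroup of $G$ on a totally ordered set is trivial.

Choose sets $\Phi_n\subset B(n)$ with $|\Phi_n|\le n$ and
$|x\Phi_n\sd\Phi_n|/|\Phi_n|\to0$ for all $x\in G$. For $x\in B(n)$, at most
$2n^{q+1}$ elements $g\in B(n)$ are separated from $gx$ by $A$. So by Lemma
\ref{smooth}, for each fixed $k$ and large $n$ there are $g^\pm\in B(n)$ with
\begin{equation}\label{plusminus}
f_n\ge0.9\mbox{ on }g^+(\Phi_n\cup B(k)),\qquad
f_n\le0.1\mbox{ on }g^-(\Phi_n\cup B(k)).
\end{equation}
The average of $f_n$ over $g\Phi_n$ changes by $o(1)$ when $g$ moves along an
edge. So it equals $\frac12+o(1)$ at some $g_n\in B(n)$. Put $D_n=g_n^{-1}A$.

Fix a nonprincipal ultrafilter on our set of integers $n$. Call a sequence $(S_n)$
of subsets of $G$ \emph{negligible} if, for each $k$, $|S_n\cap B(\frac32r+k)|$ is
bounded by a power of $n$ along the ultrafilter. The group $G$ acts on the Boolean
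algebra of sequences modulo negligible sequences, and nonzero elements are
represented by thick sets. With $x$ uniformly distributed in $\Phi_n$, the formula
$\sigma((S_n))=\lim\Prob(xw_r\in S_n)$ defines a $G$-invariant finitely additive
probability measure on this algebra. The element $D=(D_n)$ has $\sigma(D)=1/2$.

By Lemma \ref{count}, no three elements of the orbit $GD$ have eight nonzero
atoms. So its finite subfamilies have VC-dimension at most $7$ on their nonzero
atoms, and $GD$ is totally bounded in the pseudometric $\sigma(\cdot\sd\cdot)$.
The closure of the image of $G$ in the isometry group of the completion is a
compact group. By the Peter--Weyl theorem it is profinite. Hence there is a finite
index subgroup $G_0$ with $\sigma(xD\sd D)<1/100$ for all $x\in G_0$. Any six
elements of $G_0D$ then have nonzero intersection, and so do their complements.

Consider the Stone space of the algebra generated by $G_0D$. Order its points by
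putting $\xi\le\eta$ if every element of $G_0D$ containing $\xi$ contains $\eta$.
Suppose three points are pairwise incomparable. Each lies in an intersection of
two elements of $G_0D$ which omits the other two points. These three intersections
are tight, and their atoms $100,010,001,111$ are nonzero. This contradicts Lemma
\ref{count}.

So by Dilworth's theorem the Stone space is a union of two chains. The graph which
joins incomparable points is therefore bipartite. Its components are totally
ordered, as they are in any ordered set. Thus $G_0$ preserves each component. The
intersection $G_1$ of the subgroups of index at most $2$ in $G_0$ preserves the
two chains of each component, and hence fixes every point. So $G_1$ fixes $D$.

An element $x\in G_1\cap B(3n)$ is a product of $O(n)$ generators of $G_1$. Hence
$x^{-1}D_n\sd D_n$ has polynomially many points in $B(r)$, uniformly in $x$. It
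follows that $f_n(g_nx)-f_n(g_n)\to0$ uniformly along the ultrafilter. Since $G_1$
has finite index, this contradicts (\ref{plusminus}) for large $k$, and part 1 is
proved.

\head{The non-amenable case.} Suppose $G$ is not amenable and satisfies (A), (B)
and (C). We use the Hopf decomposition \cite{Aaronson} of the action of $G$ on
$(\cC,\mu\times\mu)$. On the conservative part, almost every point of a measurable
set is returned to that set by infinitely many elements of $G$. On the dissipative
part, almost every point is carried into a given set of finite measure by only
finitely many elements. Since $\cC$ is open, it is empty or has positive measure.
We reach a contradiction in each of three cases.

\head{Case 1: $\cC$ is empty.} Put
$$d_\mu(x,y)=\mu\{f\in\cS\mid\mbox{$H_f$ separates $x$ from $y$}\}.$$
This is a finite invariant pseudometric on $G$. It satisfies the four point
condition because the sets $H_f$ are nested. So it spans an $\R$-tree on which $G$
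acts by isometries.

The orbits are unbounded. Indeed, the function $f(1-f)$ is superharmonic on $G$,
and is not harmonic because $f$ is not constant. By the invariance of $\mu$, this
forces $\int f(1)(1-f(1))\,d\mu=\infty$. If $w_j,w'_j$ are independent walks, the
probability that $H_f$ separates them tends to $2f(1)(1-f(1))$. So by Fatou's
lemma the expectation of $d_\mu(w_j,w'_j)$ tends to infinity.

Every arc has a subarc, of length $c>0$ say, in a segment $[x,y]$ with $x,y\in G$.
If $g$ fixes the arc, then the set of $f$ for which $H_f$ separates both $x$ from
$y$ and $gx$ from $gy$ has measure at least $c$. By the Harnack inequality,
$g\in\Ret(\theta,c)$ for some $\theta=\theta(x,y)$. So the stabilizer of the arc
is covered by finitely many abelian cosets. By B.~H.~Neumann's lemma it is
virtually abelian, and hence abelian. Ascending chains of abelian subgroups
stabilize by (A), so the action on the minimal subtree is stable.

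By \cite[Theorem 9.5]{BF}, a finitely presented group with a nontrivial minimal
stable action on an $\R$-tree splits over a subgroup which has an arc-fixing
normal subgroup with abelian quotient. In $G$ such a subgroup is abelian. This
contradicts (B).

\head{Case 2: the dissipative part of $\cC$ has positive measure.} Let
$0<\theta\le\theta_0$ and $k\ge1$. For $f\in\cS$ and $x\in G$, let $\cC_f(x)$ be
the set of $f'\in\cC_f$ such that

(i) each corner of $f,f'$ has $x\nu$-measure at least $\theta$, and

(ii) every $y$ with $\varphi(f(y))\ge\theta$ and $\varphi(f'(y))\ge\theta$ is
within distance $k$ of $x$.

\noindent The \emph{base} of an edge of $\delta H_f$ is its endpoint in $H_f$. An
edge of $\delta H_f$ with base $x$ is \emph{marked} if $f$ changes by at least
$\theta$ along it and $\mu(\cC_f(x))\ge1/k$. For almost every dissipative pair,
the set of points $y$ in (ii) is finite for every $\theta$. So we can fix $\theta$
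and $k$ such that $\delta H_f$ has a marked edge for a set of $f$ of positive
measure.

A given $f'$ lies in $\cC_f(x)$ for at most $|B(k)|$ points $x$. Since intervals
have finite measure, this gives:

\smallskip\noindent
$(\dagger)$ \emph{A closed interval of $\cC_f$ contains $\cC_f(x)$ for only
finitely many bases $x$ of marked edges.}
\smallskip

Regard two edges of $\delta H_f$ as adjacent if they lie in a common triangle, and
call the components \emph{tracks}. Tracks are cocycles, so they are infinite by
Lemma \ref{maxprinciple}. In each track which has a marked edge, let every edge
divide a unit mass equally among the marked edges nearest to it in the track. By
the invariance of $\mu$, the integral of the mass received by a set of
representatives of the orbits of edges equals the integral of the mass they send.
The latter is finite. So we can fix $f$, and a track $\Theta\subset\delta H_f$
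with a marked edge, in which every edge receives finite mass. Then:

\smallskip\noindent
$(\ddagger)$ \emph{A subset of $\Theta$ with finite frontier and finitely many
marked edges is finite.}
\smallskip

\noindent Indeed, all of its mass goes to finitely many edges. In particular,
$\Theta$ has infinitely many marked edges.

Use the order and the notation of Lemma \ref{chain}. Let $f'\in\cC_f(x')$, and let
$x$ be the base of a marked edge with $d(x,x')>k$. By (ii), either $\tilde
f'(x)<\theta$ or $\tilde f'(x)>1-\theta$. In the first case (i) shows that
$E_f\cap E_{\tilde h}\not\subset E_{\tilde f'}$ for each $h\in\cC_f(x)$. So all of
$\cC_f(x)$ lies strictly above $f'$. In the second case, similarly, all of it lies
strictly below $f'$.

Fix one such $x'$ and $f'$. After reversing the order if necessary, $\cC_f(x)$
lies above $f'$ for infinitely many bases $x$ of marked edges of $\Theta$. Choose
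$L$ of them, $x_1,\dots,x_L$, and functions $h_i\in\cC_f(x_i)$. By $(\dagger)$
there are another base $x''$, farther than $k$ from all the $x_i$, and an
$f''\in\cC_f(x'')$ which lies above all the $h_i$. Let $u$ be the set of edges of
$\Theta$ whose bases lie in $H_{\tilde f''}-H_{\tilde f'}$. It contains the marked
edges of $\Theta$ at $x_1,\dots,x_L$.

A triangle of $\delta u$ contains two bases which are separated by $H_{\tilde f'}$
or by $H_{\tilde f''}$. By (ii), it lies within distance $k+1$ of $x'$ or $x''$.
In particular $u$ has finite frontier in $\Theta$. If $x$ is the base of a marked
edge of $u$, and is farther than $k$ from $x'$ and $x''$, then $\cC_f(x)$ lies
between $f'$ and $f''$. By $(\dagger)$ and $(\ddagger)$, the set $u$ is finite. So
(C) gives $u=\delta F+u'$ with $F$ finite and $|u'|\le K$, where $K$ does not
depend on $L$.

The total flux of the harmonic function $f$ across $\delta(F\cap H_f)$ is zero.
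The edges of $\delta(F\cap H_f)$ which lie in $\delta H_f$ all contribute with the
same sign, and the others belong to $u'$. So the former contribute at most $K$ in
absolute value. The same holds for $F-H_f$. Every edge of $u-u'$ is counted in one
of these two sums. Hence the changes of $f$ along the edges of $u$ add up to at
most $3K$. So $L\theta\le3K$, which is false for large $L$.

\head{Case 3: $\cC$ is nonempty and conservative.} Let $Z$ be a maximal abelian
subgroup. A set $J\subset\cS$ of finite positive measure is \emph{$Z$-rigid} if
$\mu(z_iJ\sd J)\to0$ for some sequence of distinct elements $z_i\in Z$. Let
$\cA_Z$ be the essential union of the $Z$-rigid sets. Then
$g\cA_Z=\cA_{gZg^{-1}}$.

\emph{The sets $\cA_Z$ are essentially disjoint.} Suppose $J$ is rigid for a
sequence $z_i\in Z$, $J'$ is rigid for a sequence $z_i'\in Z'$, and $\mu(J\cap
J')>0$. Then $z_i^{-1}J\cap z'_kJ'$ tends to $J\cap J'$ in measure. So for large
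$i,k$ the products $z_iz'_k$ all lie in one set $\Ret(\theta,c)$. By Proposition
\ref{cover} and part 1 of Lemma \ref{cosets}, $Z=Z'$.

\emph{Almost every crossing pair lies in some $\cA_Z\times\cA_Z$.} For
$(f,f')\in\cC$ and an integer $s$, let $J_s(f,f')$ be the set of $f''\in\cC_f$ for
which the closed interval between $f'$ and $f''$ has measure at most $s$. This set
has measure at most $2s$, and it increases to $\cC_f$ as $s\to\infty$. Its
indicator function defines an equivariant measurable map from $\cC$ to the
separable space $L^1(\mu)$. By conservativity, for almost every pair and each
$J=J_s(f,f')$ there are distinct $g_i\in G$ with $\mu(g_iJ\sd J)\to0$. If
$\mu(J)>0$, then by Proposition \ref{cover} a subsequence lies in one coset $Zg$,
and the quotients $g_kg_i^{-1}$ show that $J$ is $Z$-rigid. By Fubini's theorem
and symmetry, almost every crossing pair lies in some $\cA_Z\times\cA_{Z'}$. If
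$Z\ne Z'$, then by (A) the translates of this product by distinct elements of $G$
are disjoint. So it meets the conservative set $\cC$ in a null set.

A \emph{wheel} is a component, with more than one vertex, of the graph whose
vertex set is $\cS$ and whose edges are the crossing pairs. Wheels are open in
$\cS$. Fix a wheel $\cW$, with stabilizer $\Pi$. Each crossing pair has a product
neighborhood in $\cC$, and both factors must be essentially contained in the same
$\cA_Z$. So $\cW$ is essentially contained in a single $\cA_Z$. Then $\Pi$
normalizes $Z$, and therefore \emph{$\Pi$ is abelian}.

Call a triangle of $X$ \emph{singular} for $\cW$ if the sets $H_f$, $f\in\cW$,
split its three vertices in at least two different ways. \emph{A triangle is
singular for at most one wheel.} To see this, let $\cW'\ne\cW$ be a wheel and let
$f\in\cW$. For each $f'\in\cW'$, exactly one side of $f$ contains a side of $f'$.
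Crossing functions $f'$ select the same side of $f$, so this side depends only on
$\cW'$. Let $S(f)$ be the other side of $f$. Define $S(f')$ for $f'\in\cW'$
symmetrically. Then $S(f)$ and $S(f')$ are disjoint, and so are the corresponding
subsets of $G$. Let $V$ and $V'$ be the unions of these subsets over $\cW$ and
$\cW'$. They are disjoint. A triangle which is singular for $\cW$ has at least two
vertices in $V$, so it cannot be singular for $\cW'$.

It follows that the triangles singular for $\cW$ form finitely many $\Pi$-orbits.
For an edge $e$ put $\cW_e=\{f\in\cW\mid e\in\delta H_f\}$. The distinct
translates of $\cW$ are disjoint, so
\begin{equation}\label{intensity}
\sum_{e\bmod\Pi}\mu(\cW_e)\le\sum_{e\bmod G}\mu\{f\mid e\in\delta H_f\}<\infty .
\end{equation}
In a nonsingular triangle, one of the three sets $\cW_e$ is empty and the other
two are equal. When these two are nonempty, declare the two edges equivalent, and
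consider the equivalence relation so generated on the edges with
$\cW_e\neq\emptyset$. The set $\cW_e$ is constant on each class. By
(\ref{intensity}), a class with $\mu(\cW_e)>0$ is $\Pi$-finite.

Choose $f\in\cW$ outside all the null sets among the $\cW_e$. Then $\delta H_f$ is
a nonempty union of $\Pi$-finite classes. A class which contains no edge of a
singular triangle is a cocycle, so by Lemma \ref{maxprinciple} no such class
occurs. The remaining classes form finitely many $\Pi$-orbits. Hence $\delta H_f$
itself is $\Pi$-finite, which again contradicts Lemma \ref{maxprinciple}. This
completes the proof of Theorem \ref{cuts}. \qed

\section{The proofs of Theorems \ref{main} and \ref{weakhyp}}\label{proofmain}

{\bf The proof of Theorem \ref{weakhyp}.} Let $(G,\cP)$ be as in the theorem, and
let $X,Y$ be as in section \ref{groupprelim}. In either complex, a loop of length
$\ell$ bounds a chain with $O(\ell^p)$ cells, for a fixed $p\ge1$. By Lemmas
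\ref{abc} and \ref{novikov} and Theorem \ref{cuts}, $G$ does not have polynomial
cuts. That is,
\begin{equation}\label{superpoly}
\log m(R)/\log R\to\infty .
\end{equation}

\begin{lemma}\label{radius}
For every $\epsilon>0$ there is a $C_\epsilon$ with the following property. If a
$1$-cycle $z$ of $(Y,\partial Y)$ bounds a relative chain with at most $a$ cells,
then it bounds a relative chain lying within distance $C_\epsilon a^\epsilon$ of
$z$.
\end{lemma}

\begin{proof}
Let $u$ be a smallest finite $1$-cochain on $X$ with $\delta u=\bar Pz$. By
(\ref{duality}), $|u|=O(a)$. Suppose an edge of $u$ is at a large distance $D$
from $\delta u$, and translate it to an edge at $1$. A smallest filling of a loop
of length $\ell$ lies within $O(\ell^p)$ of the loop. So for some $R$ comparable
to $D^{1/p}$, the cochain $u$ vanishes on all loops of length at most $2R+1$
through $1$. Hence $u$ agrees on $B(R)$ with $\delta A$ for some set $A$.

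Changing $A$ inside $B(R-1)$ changes $u$ by a finite coboundary. So $A$ is
$R$-minimal, and $m(R)\le|u|=O(a)$. By (\ref{superpoly}), $D=O(a^\epsilon)$. The
required chain is the sum of $Pu$ and the image of $z$ under a chain homotopy from
$P\bar P$ to the identity.
\end{proof}

\begin{lemma}\label{distortion}
Two vertices of a plane which are at distance $\ell$ in $Y$ are joined in that
plane by a path whose length is bounded by a polynomial in $\ell$.
\end{lemma}

\begin{proof}
Here $G$ has dimension $2$, so the module of $1$-cycles of $Y$ is projective.
Choose an equivariant linear map $s$ from $1$-cycles to $2$-chains with $\partial
s=\mathrm{id}$. The equivariant map $s\partial$ has bounded displacement, and it
multiplies sizes by at most a constant. So $s$ takes a loop of length $\ell$ to a
chain with $O(\ell^p)$ cells. It also takes all cycles in the given plane into a
fixed neighborhood $N$ of that plane.

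Let $Z\simeq\Z^2$ be the stabilizer of the plane. We may assume that the two
vertices are $y$ and $gy$, with $g\in Z$. Join them by a geodesic $\gamma$ in $Y$
and by a path $\gamma'$ in the plane. Let $c_0$ be the part of
$c=s(\gamma+\gamma')$ which is not contained in $N$.

Let $h$ be one of two generators of $Z$, and let $\alpha$ be a fixed path in the
plane from $y$ to $hy$. Since $gh=hg$, the cycle $(1+h)(\gamma+\gamma')$ is the
sum of the loop $\gamma+g\alpha+h\gamma+\alpha$ and a cycle in the plane. Hence
$|c_0+hc_0|=O(\ell^p)$. Applying the isoperimetric inequality of $\Z^2$ to each
$Z$-orbit of cells gives $|c_0|=O(\ell^{2p})$. The chain $\gamma+\partial
c_0=\gamma'+\partial(c+c_0)$ lies in $N$, has $O(\ell^{2p})$ edges, and contains a
path from $y$ to $gy$. As $Z$ acts cocompactly on $N$, the lemma follows.
\end{proof}

Let $\hat Y$ be obtained from $Y$ by coning off each plane. Let $\gamma$ be a
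circuit of length $k$ in $\hat Y$. Let $z$ be the sum of its edges in $Y$, let $V$
be the set of its vertices in $Y$, and let $\ell$ be the diameter of $V$ in $Y$.
By Lemma \ref{distortion}, $z$ agrees modulo $\partial Y$ with a loop whose length
is polynomial in $k\ell$. By Lemma \ref{radius}, for each $\epsilon>0$ there is a
chain $c$ in $Y$, lying within distance $D=C'_\epsilon(k\ell)^\epsilon$ of $V$,
such that $\partial c+z$ lies in $\partial Y$.

The circuit passes through each cone point at most once. If it does pass through
one, then $\partial c+z$ contains a path joining the two neighboring vertices of
$\gamma$. So the $(D+1)$-neighborhood of $V$ in $Y$ is connected, and $\ell\le
k(2D+3)$. Taking $\epsilon=1/3$ gives $\ell=O(k^2)$. Hence each edge of $\hat Y$
lies in only finitely many circuits of length $k$. That is, the $1$-skeleton of
$\hat Y$ is fine.

Now take $\epsilon=1/6$, so that $D=O(\sqrt k)$. The sum of $c$ and the cone on
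$\partial c+z$ is a filling of $\gamma$ in its $O(\sqrt k)$-neighborhood. By Lemma
\ref{criterion}, the $1$-skeleton of $\hat Y$ is hyperbolic. The group $G$ acts on
it with finitely many orbits of edges and with trivial edge stabilizers. The
infinite vertex stabilizers are the conjugates of the peripheral subgroups. This
is Bowditch's definition of relative hyperbolicity \cite{Bowditch}. \qed

\head{The proof of Theorem \ref{main}.} We use three results about boundaries.

1. The boundary of a hyperbolic $PD(3)$ group, and the Bowditch boundary of a
relatively hyperbolic $PD(3)$ pair, are $2$-spheres \cite{BM,TW}.

2. A hyperbolic group whose boundary is a $2$-sphere acts properly, cocompactly
and isometrically on $\mathbb H^3$ \cite{Cannon}.

3. Statement 2 implies that a torsion-free group which is hyperbolic relative to
copies of $\Z^2$, and whose Bowditch boundary is a $2$-sphere, is Kleinian
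\cite[Corollary 1.4]{GMS}.

\begin{proposition}\label{pairs}
Let $(\Gamma,\cP_\Gamma)$ be a toral pair such that $\Gamma$ has polynomially
bounded Dehn function. Then it is the pair of a compact aspherical $3$-manifold.
\end{proposition}

\begin{proof}
Decompose the pair by Theorem \ref{jsj}, and let $(G,\cP)$ be an atoroidal piece.
The group $\Gamma$ acts on a tree of spaces in which $Y$ is a vertex space,
attached to the rest along planes. A loop of length $\ell$ in $Y$ bounds a chain
of polynomial size in the tree of spaces. The part of this chain in $Y$ fills the
loop modulo a cycle of polynomial size in $\partial Y$. Cycles in the planes have
quadratic fillings. So $G$ satisfies the hypothesis of Theorem \ref{weakhyp}, and
it is hyperbolic relative to $\cP$.

By statements 1--3, $G$ is the fundamental group of a complete hyperbolic
$3$-manifold. Since $G$ is one-ended and has Euler characteristic zero, a compact
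core of this manifold has boundary consisting of incompressible tori. These
correspond to the conjugacy classes of maximal abelian subgroups of rank $2$, and
hence to the members of $\cP$. So every piece is the pair of a compact aspherical
$3$-manifold. Isomorphisms of $\Z^2$ are induced by homeomorphisms of the torus,
so we can glue these manifolds together.
\end{proof}

This proves Theorem \ref{main} when $\Gamma$ is orientable. In general, apply it
to the orientable subgroup of index at most $2$. A $PD(3)$ group which is
virtually a closed aspherical $3$-manifold group is itself one, by geometrization;
see \cite[\S5]{Hillman}. \qed

\section{Applications}\label{appl}

{\bf Dehn functions of $PD(3)$ groups.} By geometrization and \cite{Epstein}, the
fundamental group of a closed aspherical $3$-manifold has exponential Dehn
function in the Sol case, cubic Dehn function in the Nil case, and linear or
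quadratic Dehn function otherwise. With Theorem \ref{main} this proves Corollary
\ref{characterization}. It also shows that the Dehn function of a finitely
presented $PD(3)$ group is linear, quadratic, cubic, or not bounded by any
polynomial.

\head{Coarse nonpositive curvature.} Automatic groups \cite{Epstein},
semihyperbolic groups \cite{AB} and coarse median groups \cite{Bowditch2} satisfy
quadratic isoperimetric inequalities. Groups whose asymptotic cones are all simply
connected satisfy polynomial ones \cite{Gromov}. So Wall's question has a positive
answer in each of these classes. In particular, by \cite{Scott}, the $PD(3)$
groups in these classes are coherent, as the conjecture in \cite{KK} predicts.

\head{Groups acting on coarse $PD(3)$ spaces.} Let $G$ be a one-ended
$2$-dimensional group with polynomially bounded Dehn function and Euler
characteristic zero. Suppose that $G$ acts freely and simplicially on a coarse
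$PD(3)$ space. By the main theorem of \cite{KK}, $G$ belongs to a $PD(3)$ pair.
The peripheral subgroups have Euler characteristic zero, so a subgroup of index at
most $2$ belongs to a toral pair. By Proposition \ref{pairs}, the algebraic core
which \cite{KK} assigns to this subgroup is realized by a compact $3$-manifold.

\end{document}
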